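\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[T1]{fontenc}
\usepackage[text={6.5in,9in},centering]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title[Unconditional MHD energy cascades]{Energy cascades and anomalous dissipation in physical scales of unforced 3D magnetohydrodynamic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We exhibit solutions of the unforced 3D MHD equations on a torus, with equal viscosity and resistivity $\nu$, that sustain a total energy cascade in physical scales. They start from a single datum, which is independent of $\nu$ and H\"older continuous of every order below one. For all small $\nu$ the dissipation rate stays above a positive constant, and the ensemble-averaged flux matches the ensemble-averaged dissipation, to a prescribed accuracy, from the integral scale down to a multiple of $\sqrt\nu$. Secondary results are a sharper form of the cascade criterion of Bradshaw and Gruji\'c, valid at every magnetic Prandtl number, and third-order bounds of Politano--Pouquet type.
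\end{abstract}

\maketitle

\section{Introduction}

In a turbulent conducting fluid, such as the solar wind, the viscosity $\nu$ and the resistivity $\eta$ are minute, yet energy is converted to heat at a substantial rate. The accepted explanation is the \emph{energy cascade}: the nonlinear terms of the magnetohydrodynamic equations (3D MHD) pass energy through a long \emph{inertial range} to scales at which it can be dissipated (cf.\ \cite{Bi,Al}).

This picture makes two claims. The first is that the energy flux is positive and nearly constant across the inertial range. The second, known as \emph{anomalous dissipation} or the zeroth law, is that this constant does not tend to zero with $\nu$ and $\eta$. The main phenomenologies of MHD turbulence take both for granted.

The rigorous results on the first claim for 3D MHD are conditional. Bradshaw and Gruji\'c \cite{BG}, adapting the ensemble averages of Dascaliuc and Gruji\'c \cite{DG1}, proved that the averaged total energy flux at scale $R$ is comparable to the mean dissipation rate when $R$ lies between a multiple of a Taylor micro-scale and the integral scale $R_0$. They assume that this range is nonempty and that the averaging time is at least $R_0^2/\nu$. No solution meeting these assumptions is exhibited. Moreover, for data of bounded energy, so long an averaging time forces the mean dissipation rate to be $O(\nu)$. In the hydrodynamic case, the flux laws of \cite{DG2,BCPW,No} likewise rest on a hypothesis about the dissipation.

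The second claim has been verified for passive scalars (e.g.\ \cite{DEIJ,JS}) and for the Navier--Stokes equations with specially designed, viscosity-dependent forces \cite{BD,Ch,JS,CP,Li}; see \cite{HPZZ} for the accompanying flux law. The unforced Navier--Stokes problem is recorded as open in \cite{BBDM}. For ideal MHD, Giardi and Sz\'ekelyhidi \cite{GS} construct non-conservative solutions in $C^\gamma$ for every $\gamma<1/3$, by convex integration rather than as limits of viscous flows.

The purpose of this paper is to prove both claims for solutions of 3D MHD with \emph{no forcing} and a \emph{fixed initial datum}. Our main result, Theorem \ref{thm:main} in Section \ref{sec:cascade}, gives a periodic datum, belonging to $C^\alpha$ for every $\alpha<1$, with the following property. For every sufficiently small $\nu=\eta$, the unique Leray--Hopf solution dissipates energy at a rate bounded below independently of $\nu$, and the conclusion of the cascade theorem of \cite{BG} holds, in a sharper form, at all scales between a multiple of $\sqrt\nu$ and $R_0$. To our knowledge this is the first proof of anomalous dissipation for unforced MHD with viscosity-independent data.

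There are two secondary results. Theorem \ref{thm:criterion} is a cascade criterion for general solutions and all $\nu,\eta$. It removes the restriction on the averaging time in \cite{BG} and compares flux with dissipation on the individual elements of a cover. Theorem \ref{thm:third} shows that our solutions have a negative third-order structure function, linear in the scale up to constants, and that their inviscid limits are dissipative weak solutions of ideal MHD.

Our method starts from the classical fact that an Els\"asser field does not interact with itself. When $\nu=\eta$, one Els\"asser field can be an \emph{arbitrary} planar incompressible field evolving by the heat equation, while the other is a scalar that it carries. This is a relative of the $2\frac12$-dimensional reductions in \cite{BD,BLN}, where the planar field must solve a fluid equation, and of the passive advection of pseudo-Alfv\'en waves \cite{LG}. For the planar field we use branching pipes that accumulate on a set of positive area. That geometry is due to Johansson and Sorella \cite{JS}, building on Alberti, Bianchini and Crippa \cite{ABC}, and \cite{JS} is the closest precursor of our construction. Their theorem concerns a frozen velocity field and a sequence of diffusivities. It does not apply here, because the heat flow erases our field at the very scale at which the scalar dissipates. Nor does the non-uniqueness caused by such a geometry imply dissipation \cite{Pa}. We use instead a test function argument that works for all small $\nu$. It is in the spirit of the variational bounds on heat transport by branching flows in \cite{TD}.

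The example is a special one. It is periodic, it does not depend on $x_3$, its magnetic Prandtl number is one, and its datum is not smooth. We prove no such example on $\R^3$, for $\nu\ne\eta$, or for the Navier--Stokes equations.

\section{$(K_1,K_2)$-covers and ensemble averages}\label{sec:covers}

We recall the averaging procedure of \cite{DG1,BG}, retaining only those properties of the cut-off functions that enter the estimates. The \emph{integral domain} is a ball $B(0,R_0)$. Fix $\psi_0\in C_c^\infty(B(0,2R_0))$ with $0\le\psi_0\le1$ and $\psi_0=1$ on $B(0,R_0)$. Fix also integers $K_1,K_2\ge1$ and constants $C_0\ge1$ and $\kappa\in(0,1)$.

\begin{definition}
Let $0<R\le R_0$. A \emph{$(K_1,K_2)$-cover at scale $R$} is a family $\psi_1,\dots,\psi_n\in C_c^\infty(\R^3)$ such that no point lies in more than $K_2$ of the sets $\{\psi_i>0\}$, and
\[
\Big(\frac{R_0}R\Big)^3\le n\le K_1\Big(\frac{R_0}R\Big)^3,\qquad
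0\le\psi_i\le\psi_0\le\sum_{j=1}^n\psi_j,\qquad
|\Delta\psi_i|\le \frac{C_0}{R^2}\,\psi_i^\kappa .
\]
\end{definition}

The standard example is $\psi_i=\psi_0\,\psi((\cdot-x_i)/R)$, where the $x_i$ lie on a lattice of spacing $R$ and $\psi_0,\psi$ are high powers of bump functions. It gives covers at every scale once $K_1,K_2,C_0$ are large. The \emph{ensemble average} of numbers $G_1,\dots,G_n$ attached to the elements of a cover is
\[
\langle G\rangle_R=\frac1n\sum_{i=1}^nG_i .
\]
Double integrals are taken over space and over a time interval $(0,T)$. The following lemma is from \cite{DG1}.

\begin{lemma}\label{lem:avg}
Let $f\ge0$ and $0<s\le1$. Set $G_i=\frac1{TR^3}\iint f\psi_i^s$ and $G_0=\frac1{TR_0^3}\iint f\psi_0^s$. Then $K_1^{-1}G_0\le\langle G\rangle_R\le K_2G_0$.
\end{lemma}

\begin{proof}
We have $\psi_0^s\le\sum_i\psi_i^s\le K_2\psi_0^s$ and $R_0^3\le nR^3\le K_1R_0^3$.
\end{proof}

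\section{3D incompressible MHD equations}\label{sec:mhd}

On $\R^3$, or on $\T^3_L=(\R/L\Z)^3$ with $L>4R_0$, we consider
\begin{equation}\label{eq:mhd}
\begin{aligned}
\partial_tu-\nu\Delta u+(u\cdot\nabla)u-(b\cdot\nabla)b+\nabla P&=0,\\
\partial_tb-\eta\Delta b+(u\cdot\nabla)b-(b\cdot\nabla)u&=0,\qquad \dv u=\dv b=0,
\end{aligned}
\end{equation}
where $P$ is the total pressure (see \cite{ST} for the basic theory). Write
\begin{align*}
e&=\tfrac12(|u|^2+|b|^2), & d&=\nu|\nabla u|^2+\eta|\nabla b|^2,\\
\tilde e&=\tfrac12(\nu|u|^2+\eta|b|^2), & J&=(e+P)u-(u\cdot b)b .
\end{align*}
A smooth solution satisfies the local energy equality
\begin{equation}\label{eq:lee}
\iint J\cdot\nabla\phi=\iint d\,\phi-\iint e\,\partial_t\phi-\iint\tilde e\,\Delta\phi
\end{equation}
for every test function $\phi$ compactly supported in space and in $0<t<T$.

When $\nu=\eta$, the Els\"asser fields $z^\pm=u\pm b$ obey
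\begin{equation}\label{eq:els}
\partial_tz^\pm+(z^\mp\cdot\nabla)z^\pm+\nabla P=\nu\Delta z^\pm,\qquad \dv z^\pm=0 .
\end{equation}

\begin{proposition}\label{prop:red}
Let $\nu=\eta>0$. Let $v_0\in C(\T^2_L;\R^2)$ be divergence-free, and let $\theta_0\in C^\infty(\T^2_L)$ satisfy $|\theta_0|\le1$. Define $v$ and $\theta$ by
\begin{equation}\label{eq:scalar}
v=e^{\nu t\Delta}v_0,\qquad \partial_t\theta+v\cdot\nabla\theta=\nu\Delta\theta,\qquad\theta(0)=\theta_0 .
\end{equation}
Then $|v|\le\|v_0\|_\infty$ and $|\theta|\le1$, and
\[
u=\tfrac12(v_1,v_2,\theta),\qquad b=\tfrac12(v_1,v_2,-\theta),\qquad P=0
\]
is a global solution of \eqref{eq:mhd} on $\T^3_L$, smooth for $t>0$. It is the only Leray--Hopf solution with its initial datum. For this solution,
\[
e=\tfrac14(|v|^2+\theta^2),\qquad d=\tfrac\nu2(|\nabla v|^2+|\nabla\theta|^2).
\]
\end{proposition}

\begin{proof}
The bounds, the smoothness and the energy equalities for $v$ and $\theta$ are standard linear parabolic theory. We have $z^+=(v,0)$ and $z^-=\theta e_3$, and neither depends on $x_3$. Hence both are divergence-free, $(z^-\cdot\nabla)z^+=0$, and $(z^+\cdot\nabla)z^-=(v\cdot\nabla\theta)e_3$. So \eqref{eq:els} with $P=0$ is exactly \eqref{eq:scalar}.

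Uniqueness is the usual weak--strong argument for a bounded solution. If $w^\pm$ is the difference with another Leray--Hopf solution, then
\[
\sum_\pm\Big(\tfrac12\|w^\pm(t)\|_2^2+\nu\int_0^t\|\nabla w^\pm\|_2^2\Big)\le\sum_\pm\int_0^t\|z^\pm\|_\infty\|w^\mp\|_2\|\nabla w^\pm\|_2 ,
\]
and the inequalities of Young and Gronwall give $w^\pm=0$.
\end{proof}

\section{Total energy cascade}\label{sec:cascade}

Let $\chi\in C_c^\infty(0,T)$ with $0\le\chi\le1$. The flux into a cover element, the dissipation in it, and the dissipation in the integral domain are
\[
F_i=\frac1{TR^3}\iint \chi\,J\cdot\nabla\psi_i,\qquad
D_i=\frac1{TR^3}\iint\chi\,d\,\psi_i,\qquad
E_0=\frac1{TR_0^3}\iint\chi\,d\,\psi_0 .
\]
When $E_0>0$, define
\[
\tau=\bigg(\frac{\iint\chi\,\tilde e\,\psi_0^\kappa}{\iint\chi\,d\,\psi_0}\bigg)^{1/2},\qquad
\sigma=\frac{\iint|\chi'|\,e\,\psi_0}{\iint\chi\,d\,\psi_0}.
\]
The length $\tau$ is a Taylor micro-scale. The dimensionless number $\sigma$ compares the energy stored in the integral domain with the energy dissipated there.

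\begin{theorem}\label{thm:criterion}
Let $\nu,\eta,T>0$, and let $(u,b,P)$ satisfy \eqref{eq:lee} with $E_0>0$. For every $(K_1,K_2)$-cover at scale $R$,
\begin{equation}\label{eq:l1}
\big\langle|F-D|\big\rangle_R\le K_2\Big(\sigma+C_0\frac{\tau^2}{R^2}\Big)E_0 .
\end{equation}
In particular, let $0<\epsilon<1$ and suppose that
\[
\sigma\le\frac{\epsilon}{2K_1K_2},\qquad \Big(\frac{2C_0K_1K_2}{\epsilon}\Big)^{1/2}\tau\le R\le R_0 .
\]
Then
\begin{equation}\label{eq:cascade}
\big\langle|F-D|\big\rangle_R\le\epsilon\langle D\rangle_R
\qquad\text{and}\qquad
\frac{1-\epsilon}{K_1}E_0\le\langle F\rangle_R\le(1+\epsilon)K_2E_0 .
\end{equation}
\end{theorem}

\begin{proof}
Taking $\phi=\chi\psi_i$ in \eqref{eq:lee} gives
\[
|F_i-D_i|\le\frac1{TR^3}\iint\Big(|\chi'|\,e\,\psi_i+\frac{C_0}{R^2}\chi\,\tilde e\,\psi_i^\kappa\Big).
\]
Lemma \ref{lem:avg}, with $s=1$ and $s=\kappa$, yields \eqref{eq:l1}. Under the further assumptions, the right side of \eqref{eq:l1} is at most $\epsilon E_0/K_1$. Since $E_0/K_1\le\langle D\rangle_R\le K_2E_0$ by the same lemma, \eqref{eq:cascade} follows.
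\end{proof}

\begin{remark}
The hypotheses of \cite[Section 4]{BG} include $T\ge R_0^2/\nu$ and $|\chi'|\le C_0\chi^\kappa/T$. Let $\tau_{BG}=(\nu e_0/E_0)^{1/2}$ be their Taylor scale, where $e_0=(TR_0^3)^{-1}\iint e\,(\chi\psi_0)^\kappa$. Then $\sigma\le C_0\tau_{BG}^2/R_0^2$ and $\tau^2\le(1+\eta/\nu)\tau_{BG}^2$, so the choice $\epsilon=1/2$ recovers their theorem. (We let $\chi$ vanish near $t=T$ so that \eqref{eq:lee} has no terminal term.) The first inequality in \eqref{eq:cascade} says more than a bound on the average: the elements with $|F_i-D_i|>\sqrt\epsilon D_i$ carry at most a fraction $\sqrt\epsilon$ of $\sum_iD_i$. The theorem extends to suitable weak solutions if the defect measure of the local energy inequality is added to $d$.
\end{remark}

Our main result has no hypothesis on the flow.

\begin{theorem}\label{thm:main}
Let $R_0=3$ and $0<\epsilon<1$. There exist positive constants $L,T,\nu_*,\varepsilon_*,\Lambda$, a temporal cut-off $\chi$, and divergence-free fields
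\[
u_0,b_0\in\bigcap_{\alpha<1}C^\alpha(\T^3_L),
\]
none of which depends on $\nu$, with the following property. For every $\nu=\eta\in(0,\nu_*]$, the unforced system \eqref{eq:mhd} has a unique Leray--Hopf solution with datum $(u_0,b_0)$. It is smooth for $t>0$, and it satisfies the following.
\begin{enumerate}
\item[(i)] $\varepsilon_*\le E_0\le1/\varepsilon_*$. In particular,
\[
\liminf_{\nu\to0}\ \nu\int_0^T\!\!\int_{\T^3_L}\big(|\nabla u|^2+|\nabla b|^2\big)\,dx\,dt>0 .
\]
\item[(ii)] For every $R\in[\Lambda\sqrt\nu,R_0]$ and every $(K_1,K_2)$-cover at scale $R$,
\[
\big\langle|F-D|\big\rangle_R\le\epsilon\langle D\rangle_R
\qquad\text{and}\qquad
\frac{1-\epsilon}{K_1}E_0\le\langle F\rangle_R\le(1+\epsilon)K_2E_0 .
\]
\end{enumerate}
\end{theorem}

The datum is constructed in Section \ref{sec:datum}, and the proof is completed in Section \ref{sec:diss}.

\begin{remark}
Within the class of Proposition \ref{prop:red}, the exponent $\alpha=1$ cannot be reached. If $v_0$ is Lipschitz, then $\|\nabla\theta(t)\|_2\le e^{t\|\nabla v_0\|_\infty}\|\nabla\theta_0\|_2$, and the dissipation is $O(\nu)$.
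\end{remark}

\section{A branching initial datum}\label{sec:datum}

The field $v_0$ consists of a tree of pipes that delivers fluid uniformly to a set $S\subset[0,1]^2$ of positive area, a second tree that drains $S$ without touching the first, and a return pipe. The construction has a parameter $\lambda\in(0,10^{-4}]$. From here on, $C$ denotes an absolute constant, in particular one independent of $\lambda$. We write $|\cdot|_\infty$ for the maximum norm on $\R^2$.

\subsection*{Two interlocking trees}
For $k\ge0$ put
\[
\ell_k=3^{-k},\qquad w_k=\frac{\lambda\ell_k}{(k+1)^2}.
\]
Let $\Gamma_k$ be the union of the lines $\{x_1=i\ell_k\}$ and $\{x_2=i\ell_k\}$, $i\in\Z$. Call $\{x_1=i\ell_k\}$ \emph{positive} if $i$ is even, and $\{x_2=i\ell_k\}$ \emph{positive} if $i$ is odd. Call the other lines \emph{negative}. This splits $\Gamma_k$ into $\Gamma_k^+$ and $\Gamma_k^-$, and $\Gamma_k^\pm\subset\Gamma_{k+1}^\pm$ because $3$ is odd. Define
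\[
S=\big\{x\in[0,1]^2:\ \dist(x,\Gamma_{k+1})\ge16w_k\text{ for all }k\ge0\big\},\qquad m=|S| .
\]
Then $1-m\le\sum_k64w_k/\ell_{k+1}\le320\lambda$, so $m\ge0.96$.

Let $\mathcal Q_k$ be the family of the $9^k$ closed squares into which $\Gamma_k$ divides $[0,1]^2$. Each $Q\in\mathcal Q_k$ has a corner $p^+(Q)$ where two positive lines meet, and an opposite corner $p^-(Q)$ where two negative lines meet. After a translation and reflections, and with $\ell_{k+1}$ as the unit of length, we have $Q=[0,3]^2$, $p^+(Q)=(0,0)$ and $p^-(Q)=(3,3)$. In these coordinates define the combs
\[
\mathcal C^+(Q)=\big([0,2]\times\{0\}\big)\cup\big(\{0,2\}\times[0,2]\big),\qquad
\mathcal C^-(Q)=\big([1,3]\times\{3\}\big)\cup\big(\{1,3\}\times[1,3]\big).
\]
The following facts are read off from the coordinates.
\begin{enumerate}
\item[(C1)] $\mathcal C^\pm(Q)\subset\Gamma_{k+1}^\pm$. For each of the nine squares $Q'\in\mathcal Q_{k+1}$ in $Q$, the comb $\mathcal C^\pm(Q)$ contains a path from $p^\pm(Q)$ to $p^\pm(Q')$, possibly constant, of length at most $2\ell_k$.
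\item[(C2)] $\mathcal C^\pm(Q)$ is at $|\cdot|_\infty$-distance at least $\ell_{k+1}$ from $\mathcal C^\mp(Q)$ and from $\Gamma_k^\mp$.
\end{enumerate}
The unit square has $p^+=(0,1)$ and $p^-=(1,0)$. We attach two horizontal \emph{leads}: one from $a^+=(-3,1)$ to $(0,1)$, which lies in $\Gamma_0^+$, and one from $a^-=(4,0)$ to $(1,0)$, which lies in $\Gamma_0^-$.

\subsection*{Pipes}
Fix $\varrho\in C_c^\infty(-1,1)$ with $0\le\varrho\le1$, $\int\varrho=1$, and $\varrho=1$ on $[-\frac14,\frac14]$. Put $\rho_w(x)=w^{-2}\varrho(x_1/w)\varrho(x_2/w)$. Given a polygonal path $\gamma:[0,1]\to\R^2$ of length $|\gamma|$ and widths $w\ge w'>0$, set $\omega(s)=(1-s)w+sw'$. The corresponding \emph{pipe} is the smooth field
\[
W(x)=\int_0^1\rho_{\omega(s)}(x-\gamma(s))\Big(\dot\gamma(s)+\frac{\dot\omega(s)}{\omega(s)}(x-\gamma(s))\Big)\,ds .
\]
The divergence of the integrand is $-\partial_s\big[\rho_{\omega(s)}(x-\gamma(s))\big]$. Hence
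\begin{equation}\label{eq:pipediv}
\dv W=\rho_w(\cdot-\gamma(0))-\rho_{w'}(\cdot-\gamma(1)).
\end{equation}
The support of $W$ is within $|\cdot|_\infty$-distance $w$ of $\gamma$, and
\begin{equation}\label{eq:pipebd}
\|W\|_1+(w')^2\|W\|_\infty+(w')^3\|\nabla W\|_\infty\le C(|\gamma|+w).
\end{equation}

For each $Q\in\mathcal Q_k$ and each $Q'\in\mathcal Q_{k+1}$ in $Q$, take the pipe along the path in (C1), with widths $w_k,w_{k+1}$, and multiply it by $|S\cap Q'|$. Let $V_k^\pm$ be the sum of these fields. To $V_0^\pm$ add also $m$ times the pipe of constant width $\lambda$ along the lead from $a^\pm$. Set
\[
V^\pm=\sum_{k\ge0}V_k^\pm,\qquad\Sigma_k^\pm=\supp V_k^\pm .
\]

\begin{lemma}\label{lem:trees}
\begin{enumerate}
\item[(a)] $\int_Q|V_k^\pm|\le C\ell_k^3$ for every square $Q$ of side $\ell_k$, and every point of $\Sigma_k^\pm$ is within distance $w_k$ of $\Gamma_{k+1}$.
\item[(b)] $V^\pm\in C^\alpha(\R^2)$ for every $\alpha<1$, and $\dv V^\pm=m\rho_\lambda(\cdot-a^\pm)-\mathbf 1_S$.
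\item[(c)] If $j\le k$, then $\dist(\Sigma_j^\pm,\Sigma_k^\mp)\ge w_j+\ell_k/12$.
\end{enumerate}
\end{lemma}

\begin{proof}
A square of side $\ell_k$ meets at most $C$ of the pipes in $V_k^\pm$. Each has weight at most $\ell_k^2$ and length at most $3\ell_k$. So (a) follows from \eqref{eq:pipebd} and (C1), and we also obtain
\[
\|V_k^\pm\|_\infty\le C\lambda^{-2}(k+2)^4\ell_k,\qquad\|\nabla V_k^\pm\|_\infty\le C\lambda^{-3}(k+2)^6 .
\]
By interpolation, $\sum_kV_k^\pm$ converges in $C^\alpha$ for every $\alpha<1$. By \eqref{eq:pipediv} the divergences telescope:
\[
\dv\sum_{j<k}V_j^\pm=m\rho_\lambda(\cdot-a^\pm)-\sum_{Q\in\mathcal Q_k}|S\cap Q|\,\rho_{w_k}(\cdot-p^\pm(Q)),\qquad k\ge1 .
\]
The last sum tends to $\mathbf 1_S$ in distributions, which proves (b).

For (c), let $x\in\Sigma_j^+$ and $y\in\Sigma_k^-$; the other choice of signs is symmetric. Choose $x'$ and $y'$ on the paths of pipes of nonzero weight in $V_j^+$ and $V_k^-$, with $|x-x'|_\infty\le w_j$ and $|y-y'|_\infty\le w_k\le w_j$. Put $h=|x'-y'|_\infty$.

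We first show that $h\ge\ell_k/3$. If $j<k$, then $x'\in\Gamma_{j+1}^+\subset\Gamma_k^+$, and (C2) applies. If $j=k$ and the two points lie on the combs of one square, (C2) applies again. If they lie on combs of different squares, a line of $\Gamma_k$ separates those squares, and by (C2) one of the two points is at distance at least $\ell_{k+1}$ from that line. If $k=0$ and one point is on a lead, use (C2) and the fact that the leads lie in $\Gamma_0^\pm$. The two leads are at distance one from each other.

Next, $h\ge4w_j$. For $k=0$ this follows from $h\ge1/3$. For $k\ge1$, the point $y'$ lies in a square of $\mathcal Q_k$ that meets $S$, while $x'\in\Gamma_{j+1}$. The definition of $S$ gives $h\ge16w_j-\ell_k\ge16w_j-3h$, as claimed. Therefore
\[
|x-y|\ge h-2w_j\ge h/2\ge\max(2w_j,\ell_k/6)\ge w_j+\ell_k/12 .\qedhere
\]
\end{proof}

\subsection*{The datum}
Given an integer $N\ge1$, put
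\[
T=2\pi(N+2),\qquad U=m/\lambda\ge1,\qquad L=UT+20 .
\]
Let $V^0$ be $m$ times the pipe of constant width $\lambda$ along the path $(4,0)\to(4,1)\to(L-3,1)$. This path runs from $a^-$ to $a^++Le_1$. Define $v_0$ as the $L\Z^2$-periodization of $V^+-V^-+V^0$.

By Lemma \ref{lem:trees}(b) and \eqref{eq:pipediv}, $v_0$ is divergence-free and lies in $C^\alpha(\T^2_L)$ for every $\alpha<1$. Its supremum is bounded independently of $N$. With $\Omega=(-1,2)^2$, the construction gives
\begin{align}
v_0&=V^+-V^- &&\text{within distance $1$ of }\Omega,\label{eq:near}\\
v_0&=U\varrho\Big(\frac{x_2-1}\lambda\Big)e_1&&\text{for }5-L<x_1<-\lambda,\ |x_2-1|<1 .\label{eq:shear}
\end{align}
In the straight pipe \eqref{eq:shear} we place a wave train. Fix $g\in C_c^\infty(-\frac14,\frac14)$ with $0\le g\le1$ and $\int g=\frac14$. Choose $f\in C_c^\infty(-UT-2,-5)$ with $0\le f\le1$ and $f=1$ on $[-UT-1,-6]$. Let $\theta_0$ be the periodization of
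\[
\cos(x_1/U)\,f(x_1)\,g\Big(\frac{x_2-1}\lambda\Big).
\]
The datum of Theorem \ref{thm:main} is
\[
u_0=\tfrac12(v_0,\theta_0),\qquad b_0=\tfrac12(v_0,-\theta_0),
\]
for values of $\lambda$ and $N$ to be chosen below.

\section{Anomalous dissipation in the integral domain}\label{sec:diss}

Let $v,\theta$ solve \eqref{eq:scalar} with the data just defined. We will see that, if little is dissipated, then the mean of $\theta$ over $S$ must follow the incoming wave and must also be nearly constant in time. These two requirements are incompatible.

The test functions that express this are built from smooth majorants of the two trees. For $0<\delta\le1$ and $M\ge1$, set
\[
\mathcal K_\delta(x)=\delta^{-2}e^{-|x|/\delta},\qquad A^\pm=\mathcal K_\delta*\sum_{k\ge0}|V_k^\pm|,
\]
and
\[
\xi^\pm=\frac{A^\pm}{A^++A^-+M\delta},\qquad\xi^0=1-\xi^+-\xi^-=\frac{M\delta}{A^++A^-+M\delta}.
\]
Since $|\nabla A^\pm|\le A^\pm/\delta$, we have
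\begin{equation}\label{eq:gradxi}
|\nabla\xi^\pm|,\ |\nabla\xi^0|\le2/\delta .
\end{equation}
The next lemma says that the blurred trees overlap only where they are of size about $\delta$, and that they are much larger than $\delta$ only on a small set.

\begin{lemma}\label{lem:overlap}
With $C$ independent of $\lambda,\delta$ and $M$,
\[
\|\min(A^+,A^-)\|_{L^2(\Omega)}\le C\delta,\qquad\int_\Omega(\xi^++\xi^-)\le C(\lambda+M^{-1/4}).
\]
\end{lemma}

\begin{proof}
Write
\[
r_k=\ell_k/\delta,\qquad h_k^\pm(x)=\dist(x,\Sigma_k^\pm)/\delta,\qquad s_k(x)=\dist(x,\Gamma_{k+1})/\delta,
\]
and let $q$ be the largest index with $r_q\ge1$. For $y\in\Sigma_k^\pm$ we have $e^{-|x-y|/\delta}\le e^{-h_k^\pm(x)/2}e^{-|x-y|/(2\delta)}$. Summing over a lattice of squares of side $\ell_k$ and using Lemma \ref{lem:trees}(a), we find
\[
\mathcal K_\delta*|V_k^\pm|\le C\delta^{-2}\ell_k^3(1+\delta/\ell_k)^2e^{-h_k^\pm/2}=C\delta\,r_k(1+r_k)^2e^{-h_k^\pm/2}.
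\]
The terms with $k>q$ sum to at most $C\delta$. Hence
\begin{equation}\label{eq:A}
A^\pm\le C\delta\Big(1+\sum_{k\le q}\alpha_k^\pm\Big),\qquad\alpha_k^\pm:=r_k^3e^{-h_k^\pm/2}.
\end{equation}
We also use two elementary facts:
\begin{equation}\label{eq:lines}
s_k\le h_k^\pm+\frac{w_k}\delta,\qquad\int_\Omega e^{-cs_k}\,dx\le\frac C{c\,r_k}\quad(c>0).
\end{equation}
The first follows from Lemma \ref{lem:trees}(a). The second holds because at most $C/\ell_k$ lines of $\Gamma_{k+1}$ meet $\overline\Omega$.

By \eqref{eq:A}, and because the minimum is subadditive in each non-negative argument,
\[
\min(A^+,A^-)\le C\delta\Big(1+\sum_{j,k\le q}\min(\alpha_j^+,\alpha_k^-)\Big).
\]
By symmetry it suffices to treat the terms with $j\le k$. For these, Lemma \ref{lem:trees}(c) gives $h_j^++h_k^-\ge w_j/\delta+r_k/12$. Together with \eqref{eq:lines}, this implies $2(h_j^++h_k^-)\ge s_j+r_k/12$. Therefore
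\[
\min(\alpha_j^+,\alpha_k^-)\le(\alpha_j^+)^{1/12}(\alpha_k^-)^{11/12}\le r_j^{1/4}r_k^3e^{-(h_j^++h_k^-)/24}\le r_j^{1/4}e^{-s_j/48}\,r_k^3e^{-r_k/576}.
\]
The $r_k$ form a geometric sequence, so $\sum_{k\le q}r_k^3e^{-r_k/576}\le C$. By \eqref{eq:lines}, the $L^2(\Omega)$ norm of $r_j^{1/4}e^{-s_j/48}$ is at most $Cr_j^{-1/4}$. Since $\sum_{j\le q}r_j^{-1/4}\le C$, the first estimate follows.

For the second, \eqref{eq:A} gives
\[
\xi^\pm\le\min\Big(1,\frac{A^\pm}{M\delta}\Big)\le\frac CM+\sum_{k\le q}\min\Big(1,\frac{C\alpha_k^\pm}M\Big).
\]
The part of $\Omega$ within $2w_k$ of $\Gamma_{k+1}$ has area at most $Cw_k/\ell_k=C\lambda(k+1)^{-2}$. On the rest of $\Omega$ we have $h_k^\pm\ge s_k/2$, and the inequality $\min(1,y)\le y^{1/4}$ bounds the $k$th term by $CM^{-1/4}r_k^{3/4}e^{-s_k/16}$. By \eqref{eq:lines}, its integral is at most $CM^{-1/4}r_k^{-1/4}$. Summing over $k\le q$ completes the proof.
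\end{proof}

Let $\zeta(x)=\zeta_1(x_1)\zeta_1(x_2)$, where $\zeta_1$ is smooth, equals $1$ on $[-2\lambda,1+2\lambda]$, vanishes outside $[-3\lambda,1+3\lambda]$, and is monotone on the two intervals in between. Then $\|\zeta-\mathbf 1_S\|_1\le C\lambda$. By Lemma \ref{lem:overlap} we can \emph{fix} $\lambda$ and $M$, independently of $N$, so that
\begin{equation}\label{eq:small}
\|\zeta-\mathbf 1_S\|_1+\int_\Omega(\xi^++\xi^-)\le\frac1{30}\qquad\text{for all }0<\delta\le1 .
\end{equation}
From now on, $C$ may depend on these fixed values.

\begin{proposition}\label{prop:diss}
There is an absolute constant $c_*>0$ with the following property. For every $N\ge1$ there is $\nu_*>0$ such that
\[
\nu\int_{2\pi n}^{2\pi(n+1)}\!\!\int_\Omega|\nabla\theta|^2\,dx\,dt\ge\frac{c_*}n\qquad\text{for }1\le n\le N\text{ and }0<\nu\le\nu_* .
\]
\end{proposition}

\begin{proof}
Fix $N$ and $n$. Put $I=[2\pi n,2\pi(n+1)]$, and use the functions $A^\pm,\xi^\pm,\xi^0$ with
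\[
\delta=\sqrt{2\pi n\nu}.
\]
They do not depend on time. Below, $o(1)$ tends to zero as $\nu\to0$, uniformly for $t\in I$. We write $G(t)=\|\nabla\theta(t)\|_{L^2(\Omega)}$.

\emph{Step 1: the velocity.} For $t\in I$ we have $\delta^2\le\nu t\le2\delta^2$. The planar heat kernel at time $\nu t$ is therefore at most
\[
\frac1{4\pi\delta^2}e^{-|x|^2/(8\delta^2)}\le\frac{e^2}{4\pi}\mathcal K_\delta(x)\le\mathcal K_\delta(x).
\]
So the fields $W^\pm=e^{\nu t\Delta}V^\pm$, with the heat flow taken on $\R^2$, satisfy $|W^\pm|\le A^\pm$. By \eqref{eq:near}, for small $\nu$,
\[
|v-(W^+-W^-)|\le Ce^{-1/(4\nu t)}\le\delta\qquad\text{on }\Omega .
\]
It follows that, on $\Omega$,
\begin{align*}
|\xi^+v-W^+|&\le(1-\xi^+)A^++\xi^+A^-+\delta\le2\min(A^+,A^-)+(M+1)\delta,\\
|\xi^0v|&\le(M+1)\delta .
\end{align*}
For small $\nu$ we also have $|\nabla\zeta|\le1/\delta$. Using Lemma \ref{lem:overlap}, \eqref{eq:gradxi} and $\nu\le\delta^2$, we obtain
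\begin{equation}\label{eq:err}
\|\zeta(\xi^+v-W^+)\|_2+\|\zeta\xi^0v\|_2+\nu\|\nabla(\zeta\xi^+)\|_2+\nu\|\nabla(\zeta\xi^0)\|_2\le C\delta .
\end{equation}

\emph{Step 2: two balances.} Define
\[
X=\int\theta\,\zeta\xi^+,\qquad Y=\int_S\theta,\qquad Z=\int\theta\,\zeta\xi^0,\qquad\Phi=\int\theta\,V^+\cdot\nabla\zeta .
\]
Since $|\theta|\le1$, \eqref{eq:small} gives
\begin{equation}\label{eq:XY}
|X|\le\tfrac1{30},\qquad|Y-Z|\le\tfrac1{30}.
\end{equation}
Testing \eqref{eq:scalar} with $\zeta\xi^0$ and using \eqref{eq:err}, we get
\begin{equation}\label{eq:Z}
|Z'|=\Big|\int\big(\zeta\xi^0v+\nu\nabla(\zeta\xi^0)\big)\cdot\nabla\theta\Big|\le C\delta G .
\end{equation}
Testing with $\zeta\xi^+$ in the same way,
\[
X'=-\int\zeta W^+\cdot\nabla\theta+\mathcal E=\int\theta\,\big(W^+\cdot\nabla\zeta+\zeta\dv W^+\big)+\mathcal E,\qquad|\mathcal E|\le C\delta G .
\]
As $\nu\to0$, $W^+\to V^+$ uniformly. By Lemma \ref{lem:trees}(b), $\dv W^+\to m\rho_\lambda(\cdot-a^+)-\mathbf 1_S$ in $L^1$. The function $\zeta$ equals $1$ on $S$ and vanishes on the support of $\rho_\lambda(\cdot-a^+)$. Hence
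\begin{equation}\label{eq:X}
X'=\Phi-Y+\mathcal E+o(1).
\end{equation}

\emph{Step 3: the inflow.} Apart from its lead, $V^+$ is supported in $[-\lambda,1+\lambda]^2$, where $\nabla\zeta=0$. So $V^+\cdot\nabla\zeta$ is supported in the rectangle $\Pi=[-3\lambda,-2\lambda]\times[1-\lambda,1+\lambda]$, where it equals $U\varrho((x_2-1)/\lambda)\,\zeta_1'(x_1)$.

Because $v\to v_0$ uniformly on $[0,T]$, every weak-$*$ limit $\bar\theta$ of $\theta$ as $\nu\to0$ solves $\partial_t\bar\theta+\dv(v_0\bar\theta)=0$ with datum $\theta_0$. Backward characteristics from $\Pi\times[0,T]$ stay in the region \eqref{eq:shear}, where $v_0$ is a smooth shear. Thus, on $\Pi\times I$,
\[
\bar\theta(x,t)=\theta_0\Big(x_1-Ut\varrho\Big(\frac{x_2-1}\lambda\Big),x_2\Big)=\cos\Big(\frac{x_1}U-t\Big)\,g\Big(\frac{x_2-1}\lambda\Big).
\]
Here we used that $\varrho=1$ on $\supp g$ and that $f(x_1-Ut)=1$. All limit points therefore agree on $\Pi\times I$, and
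\begin{equation}\label{eq:inflow}
\lim_{\nu\to0}\int_I\Phi\cos t\,dt=\frac{\pi m}4\int_{-3\lambda}^{-2\lambda}\zeta_1'(x_1)\cos\frac{x_1}U\,dx_1\ge\frac{\pi m}4\cos(3\lambda)>\frac23 .
\end{equation}

\emph{Step 4: conclusion.} Multiply \eqref{eq:X} by $\cos t$ and integrate over $I$. Integrating by parts and using \eqref{eq:XY},
\[
\Big|\int_IX'\cos t\,dt\Big|\le\frac6{30},\qquad\Big|\int_I(Y-Z)\cos t\,dt\Big|\le\frac4{30}.
\]
Since $\sin t$ vanishes at both ends of $I$, \eqref{eq:Z} gives
\[
\Big|\int_IZ\cos t\,dt\Big|=\Big|\int_IZ'\sin t\,dt\Big|\le C\delta\int_IG\,dt .
\]
Combining these bounds with \eqref{eq:inflow}, we get $\frac23\le\frac13+C\delta\int_IG\,dt+o(1)$. So, for all small $\nu$,
\[
\frac14\le C\delta\Big(\int_IG^2\,dt\Big)^{1/2}=C\sqrt{2\pi n}\,\Big(\nu\int_IG^2\,dt\Big)^{1/2}.
\]
The constant $C$ does not depend on $n$ or $N$. As there are only finitely many $n\le N$, a single $\nu_*$ serves for all of them.
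\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Existence, uniqueness and smoothness are given by Proposition \ref{prop:red}. Choose $\chi$ equal to $1$ on $[2\pi,T-2\pi]$ and monotone on either side of this interval, so that $\int|\chi'|=2$. The ball $B(0,3)$ contains $\Omega\times(-1,1)$, and $d\ge\frac\nu2|\nabla\theta|^2$. Hence, for $\nu\le\nu_*$, Proposition \ref{prop:diss} gives
\[
\iint\chi\,d\,\psi_0\ge\sum_{n=1}^N\frac{c_*}n\ge c_*\log(N+1).
\]
On the other hand, $e\le\frac14(\|v_0\|_\infty^2+1)\le C$, independently of $N$ and $\nu$, and $\tilde e=\nu e$. Therefore
\[
\sigma\le\frac C{\log(N+1)},\qquad\tau^2\le\frac{CT\nu}{\log(N+1)}.
\]
Fix $N$ so large that $\sigma\le\epsilon/(2K_1K_2)$. This determines $L$, $T$, $\chi$, $\nu_*$ and the datum. The lower bound in (i) is now proved, and the upper bound follows from the global energy equality. Part (ii) follows from Theorem \ref{thm:criterion}, with
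\[
\Lambda^2=\frac{2C_0K_1K_2}{\epsilon}\cdot\frac{CT}{\log(N+1)} .\qedhere
\]
\end{proof}

\section{Locality of the flux and third-order laws}\label{sec:third}

Locality in the sense of \cite{DG1,BG} concerns the flux without normalization by volume, $\Psi_R=R^3\langle F\rangle_R$. For the solutions of Theorem \ref{thm:main}, part (ii) gives at once
\[
\frac{1-\epsilon}{(1+\epsilon)K_1K_2}\Big(\frac rR\Big)^3\le\frac{\Psi_r}{\Psi_R}\le\frac{(1+\epsilon)K_1K_2}{1-\epsilon}\Big(\frac rR\Big)^3,\qquad r,R\in[\Lambda\sqrt\nu,R_0].
\]

The $F_i$ measure transport into regions of size $R$. The transfer between scales can also be measured through increments $\delta_hz=z(\cdot+h)-z$. Set
\[
\mathcal Y(R)=\fint_0^T\!\fint_{\T^3_L}\fint_{\mathbb S^2}(\delta_{R\omega}z^+\cdot\omega)\,|\delta_{R\omega}z^-|^2\,d\omega\,dx\,dt,\qquad
\varepsilon^-=\nu\fint_0^T\!\fint_{\T^3_L}|\nabla z^-|^2\,dx\,dt .
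\]
Politano and Pouquet \cite{PP} predict that $\mathcal Y(R)=-\frac43\varepsilon^-R$ in the inertial range. We obtain two-sided bounds, with the predicted constant on one side, and an exact law in the inviscid limit. The argument is the usual one based on the K\'arm\'an--Howarth--Monin identity (cf.\ \cite{BCPW,No}). Proposition \ref{prop:diss} is what makes the flux nonzero.

\begin{theorem}\label{thm:third}
For the solutions of Theorem \ref{thm:main}, there are constants $C_1,\Lambda_1,R_1>0$, independent of $\nu\le\nu_*$, such that $\varepsilon^-\ge1/C_1$ and
\[
\tfrac43(1-\epsilon)\,\varepsilon^-R\le-\mathcal Y(R)\le C_1\varepsilon^-R\qquad\text{for }\Lambda_1\sqrt\nu\le R\le R_1 .
\]
Moreover, every sequence $\nu\to0$ has a subsequence along which $z^\pm(t)\rightharpoonup\bar z^\pm(t)$ in $L^2$ for all $t\in[0,T]$. The limit is a bounded weak solution of ideal MHD with datum $(u_0,b_0)$, and it has strictly less energy at time $T$ than at time $0$. Along this subsequence,
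\[
\lim_{R\to0}\lim_{\nu\to0}\frac{\mathcal Y(R)}R=-\frac43\,\bar\varepsilon,\qquad\bar\varepsilon:=\frac1{2T}\fint_{\T^3_L}\big(|\bar z^-(0)|^2-|\bar z^-(T)|^2\big)\ge\frac1{C_1}.
\]
\end{theorem}

\begin{proof}
Regard $\theta$ as a function on $\T^3_L$ and put $B(h,t)=\fint\theta(x+h,t)\theta(x,t)\,dx$, so that $|B|\le1$. The energy equality for $\theta$ and Proposition \ref{prop:diss} give
\[
\frac{c_*}{TL^2}\le\varepsilon^-=\frac{B(0,0)-B(0,T)}{2T}\le1 .
\]
From \eqref{eq:scalar} and incompressibility,
\[
\partial_tB=\tfrac12\dv_h\fint\delta_hz^+\,|\delta_h\theta|^2\,dx+2\nu\Delta_hB .
\]
Average this over $|h|\le R$ and $0<t<T$, and apply the divergence theorem. Since $|\nabla_hB|\le(\fint|\nabla\theta|^2)^{1/2}$, we obtain
\begin{equation}\label{eq:khm}
\bigg|-\frac{3\mathcal Y(R)}{4R}-\frac1{2T}\fint_{|h|\le R}\big(B(h,0)-B(h,T)\big)\,dh\bigg|\le\frac{3\sqrt{\nu\varepsilon^-}}R\le\frac{3\sqrt\nu}R .
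\end{equation}
Now $B(h,T)\le B(0,T)$ and $B(h,0)\ge B(0,0)-\frac12|h|^2\|\nabla\theta_0\|_\infty^2$. Hence
\[
\varepsilon^--\frac{R^2\|\nabla\theta_0\|_\infty^2}{4T}-\frac{3\sqrt\nu}R\le-\frac{3\mathcal Y(R)}{4R}\le\frac1T+\frac{3\sqrt\nu}R .
\]
As $\varepsilon^-$ is bounded below, the two-sided estimate follows for $\Lambda_1$ large and $R_1$ small.

The functions $\theta$ are uniformly bounded, and by \eqref{eq:scalar} they are uniformly Lipschitz in time with values in $H^{-2}$. So a subsequence converges weakly in $L^2$, at every time, to some $\bar\theta$. Since $v\to v_0$ uniformly, the products in \eqref{eq:els} pass to the limit. Thus $\bar z^+=(v_0,0)$ and $\bar z^-=\bar\theta e_3$ solve ideal MHD. Weak lower semicontinuity gives $\bar\varepsilon\ge\liminf\varepsilon^->0$. Because $\bar z^+$ is steady, the total energy drops.

Finally, averaging over balls of radius $R$ is a compact operator on $L^2(\T^3_L)$. We may therefore let $\nu\to0$ in \eqref{eq:khm}, which replaces $\theta(T)$ by $\bar\theta(T)$. Letting $R\to0$ then gives the last assertion.
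\end{proof}

\end{document}
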